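\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\def \n{\noindent}
\def \vs{\vskip 0.1in}
\def \mc{\mathcal}
\def \CC{\mathbb{C}}
\def \PP{\mathbb{P}}
\def \QQ{\mathbb{Q}}
\def \om{\overline{\mathcal{M}}}
\def \Mor{\mathrm{Mor}}

\title[Extremal transitions and quantum periods]{Singular Fano varieties,
extremal transitions and quantum periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine how the quantum period changes under an extremal transition
through a Fano variety of any dimension with arbitrary canonical
singularities. After a change of variables, the period of the resolution
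has polynomial coefficients. The period of each smoothing is its value at
a point with non-negative integer coordinates, and these integers are read
off locally from the smoothing. We also show that the quantum period of a
projective manifold decides which adjoint classes are pseudo-effective.
Hence the time at which the minimal model program reaches a Mori fibre
space is a symplectic invariant.
\end{abstract}
\maketitle

\section{Introduction}\label{sect_1}

Li and Ruan \cite{LR} computed the change of the Gromov-Witten invariants
of a threefold under the two surgeries attached to a node, the flop and the
conifold transition. Chen, Li, Zhang and Zhao \cite{CLZZ} began to extend
this to the singularities of the minimal model program, and asked how
quantum cohomology changes under transitions and flops through them. For
their orbi-conifolds, the flop is treated in \cite{CLZZ} and \cite{CLZ}.
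These works start from an equation for the singularity. In higher dimensions
there is no list of equations to start from.

In this paper we study a series of invariants that can be handled without
one. Let $X$ be a complex projective manifold of dimension $n$. For a curve
class $\beta$ (always taken modulo torsion) with $d=-K_X\cdot\beta\geq 2$, set
\begin{equation}\label{eqn_1.1}
G^X_\beta=\int_{[\om_{0,1}(X,\beta)]^{vir}}\psi^{d-2}\,ev^\ast[pt].
\end{equation}
Set $G^X_0=1$, and $G^X_\beta=0$ for the remaining classes. The series
$\sum G^X_\beta q^\beta$ is the {\em quantum period} of $X$. It is the
component of the $J$-function along the unit, and it is the invariant by which
\cite{CCGGK} proposes to classify Fano manifolds.

Singular Fano varieties arise as limits of smooth ones, and as fibres of
Mori fibre spaces. We prove a theorem on the quantum period for each of
these two situations.

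\subsection{Extremal transitions}\label{sect_1.1}
An {\em extremal transition} consists of a crepant resolution $X$ and a
smoothing $Y$ of the same variety $\bar X$. One expects the quantum
cohomology of $Y$ to be a specialization of that of $X$; for small
resolutions this goes back to Ruan's naturality conjecture \cite{R}. Such results are
known for small transitions of threefolds \cite{LR}, for primitive
contractions of a surface to a point in a threefold \cite{LWW}, for
hypersurfaces related by toric blow-ups \cite{MS}, and for some toric
degenerations \cite{IX}.

Let $\bar X$ be a Fano variety with canonical singularities and let
$\rho:X\to\bar X$ be any projective resolution. Denote by
$$
E_1,\ldots,E_\kappa\subset X
$$
the exceptional divisors of discrepancy zero. Call a class $\beta$ {\em
crepant} if $K_X\cdot\beta=K_{\bar X}\cdot\rho_\ast\beta$. When $\rho$ is
crepant, so is every class.

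In \S\ref{sect_2} we define a number $n_\beta\geq 0$ as a degree of the space
of maps $\PP^1\to X$ of class $\beta$ through a very general point. No virtual
class is involved. For $\beta\neq 0$ it is positive exactly when $\beta$ is
the class of a free rational curve, and then $E_i\cdot\beta\geq 0$. Only
finitely many such $\beta$ lie over a given class of $\bar X$.

By a smoothing we mean a general fibre $Y$ of a flat projective
$\QQ$-Gorenstein family over a smooth curve, whose special fibre is $\bar X$
and whose other fibres are smooth. It comes with a map $H_2(Y)\to H_2(\bar X)$.

\begin{theorem}\label{theorem_1.1}
{\em (1)} There are power series $\sigma_1,\ldots,\sigma_\kappa$ with
constant term $1$, in the Novikov variables of the crepant classes contracted
by $\rho$, such that
\begin{equation}\label{eqn_1.2}
\sum_{\beta\ \mathrm{crepant}}G^X_\beta\, q^\beta
=\sum_{\beta\ \mathrm{crepant}}n_\beta\, q^\beta
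\prod_{i=1}^\kappa\sigma_i^{E_i\cdot\beta}.
\end{equation}
{\em (2)} For every smoothing $Y$ there are integers
$c_1,\ldots,c_\kappa\geq 0$ such that, for all $\gamma\in H_2(\bar X)$,
\begin{equation}\label{eqn_1.3}
\sum_{\beta'\mapsto\gamma}G^Y_{\beta'}
=\sum_{\beta\ \mathrm{crepant},\ \beta\mapsto\gamma}n_\beta
\prod_{i=1}^\kappa c_i^{E_i\cdot\beta}.
\end{equation}
Here $0^0=1$.
\end{theorem}

The singularities need not be isolated, toric or of complete intersection
type. The integer $c_i$ counts the ways in which an open piece of $Y$
converges to a neighborhood in $X$ of a general point of $E_i$ (see
\S\ref{sect_3}).

Let $G^X(t)=\sum G^X_\beta q^\beta t^{-K_X\cdot\beta}$ and
$G^Y(t)=\sum G^Y_\beta t^{-K_Y\cdot\beta}$. Let $L_X$ and $L_Y$ be nonzero
differential operators of least order, polynomial in $t$, that annihilate
these series. They are the quantum differential operators of $X$ and $Y$.

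\begin{corollary}\label{cor_1.2}
Suppose that $\rho$ is crepant.
\begin{enumerate}
\item If $\rho$ is small, then
$\sum_{\beta'\mapsto\gamma}G^Y_{\beta'}=\sum_{\beta\mapsto\gamma}G^X_\beta$,
and both sums are finite.
\item In the variables
$\tilde q^\beta=q^\beta\prod\sigma_i^{E_i\cdot\beta}$, the operator $L_X$ can
be chosen with Laurent polynomial coefficients. The operator $L_Y$ is a right
factor of a nonzero limit of multiples of $L_X$ as
$\tilde q^\beta\to\prod c_i^{E_i\cdot\beta}$.
\end{enumerate}
\end{corollary}

Part (1) is the formula of Li and Ruan for the invariants \eqref{eqn_1.1},
in every dimension. We stress that the theorem concerns the period and its
differential equation. We do not compare the full quantum rings, and the
proof uses the Fano hypothesis.

For $\bar X$ smooth, the equality $G_\beta=n_\beta$ is essentially due to
Mandel \cite{Ma}, and \S\ref{sect_2} is a version of his dimension count. For
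$\bar X$ toric, \eqref{eqn_1.2} is familiar from toric mirror symmetry (cf.
\cite{CLLT}). Formulas like \eqref{eqn_1.3} were predicted for small toric
degenerations in \cite{BCKS} and \cite{Ba}, and toric degenerations have been
treated with holomorphic discs in \cite{NNU}, \cite{GM} and \cite{To}.

\subsection{Mori fibre spaces and symplectic invariance}\label{sect_1.2}
Now let $X$ be any projective manifold. Koll\'ar \cite{K2} and Ruan \cite{R2}
showed that Gromov-Witten invariants detect uniruledness. By \cite{BDPP}, this
means that they decide whether $K_X$ is pseudo-effective. If it is not, the
minimal model program with scaling of an ample class $A$ ends in a Mori fibre
space \cite{BCHM}, at the time
$$
a(X,A)=\inf\{a\;|\;K_X+aA \mbox{ is pseudo-effective}\}.
$$
This number is the Fujita invariant, and its negative is the Kodaira energy.
On the way the program passes through flips and terminal singularities, for
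which no symplectic description is available in general.

\begin{theorem}\label{theorem_1.3}
Let $A$ be an ample real divisor class on a projective manifold $X$. Then
$K_X+A$ is pseudo-effective if and only if
\begin{equation}\label{eqn_1.4}
G^X_\beta=0\quad\mbox{whenever}\quad (K_X+A)\cdot\beta<0.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor_1.4}
Let $\phi:X\to X'$ be a symplectic deformation equivalence of projective
manifolds.
\begin{enumerate}
\item If $X$ is uniruled and $A'$, $A=\phi^\ast A'$ are ample, then
$a(X,A)=a(X',A')$.
\item If $X$ and $X'$ are Fano, $\phi$ identifies their pseudo-effective cones.
\end{enumerate}
\end{corollary}

For other birational properties that are symplectic in low dimensions, see
\cite{Vo}, \cite{Ti} and \cite{Wu}.

\section{Based rational curves}\label{sect_2}

We use the standard facts on free curves from \cite[II.3 and II.7]{K}. A
nonconstant $f:\PP^1\to X$ is {\em free} if $f^\ast T_X$ is globally generated.
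Then its anticanonical degree $d$ is at least $2$, the space
$\Mor(\PP^1,X)$ is smooth of dimension $d+n$ at $f$, and the evaluation map is a
submersion there. The non-free curves in a bounded family lie in a proper closed
subset. A sum of classes of free curves is the class of a free curve.

\subsection{Definitions}\label{sect_2.1}
Let $Z\subset\PP^M$ be a projective variety containing $x=[1,0,\ldots,0]$. Let
$A_e$ be the affine space of tuples $F=(F_0,\ldots,F_M)$ of polynomials in $w$,
with $F_0$ monic of degree $e$ and the others of smaller degree. Give the
coefficients of $w^{e-j}$ the weight $j$, and set
$$
P_e=[(A_e\setminus\{0\})/\CC^\ast].
$$

Consider a genus zero stable map $f:(C,p_1,p_2)\to Z$ of degree $e>0$ with
$f(p_1)=x$. The component $C_0$ containing $p_1$ is the {\em main component}.
The trees attached to it are the {\em tails}; by stability they have positive
degree. Choose a coordinate $w$ on $C_0$ with $p_1$ at $\infty$, and with $p_2$,
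or the tail containing $p_2$, at $0$. Multiply the tuple that defines $f|_{C_0}$
by $(w-w_T)^{\deg T}$ for each tail $T$, where $w_T$ is its point of
attachment. The result lies in $A_e$, and it is not the origin because $C_0$ is
stable. This defines a morphism
$$
\pi:\om_{0,2}(Z,e)_x\to P_e,
$$
which is Givental's map to the linear sigma model \cite{Gi}. The subscript
denotes the fibre of $ev_1$. A choice of $w$ is the same as a nonzero cotangent
vector at $p_1$, and $\pi^\ast c_1(\mc O(1))=\psi_1$.

Let $\rho:X\to Z$ be a birational morphism from a projective manifold, and let
$x$ be very general. Let $V_\beta$ be the space of maps
$(\PP^1,\infty)\to (X,x)$ of class $\beta\neq 0$. It is smooth of pure dimension
$d=-K_X\cdot\beta$, and it injects into the appropriate $A_e$.
\begin{defn}\label{defn_2.1}
$n_\beta$ is the integral of $c_1(\mc O(1))^{d-1}$ over the closure of the image
of $V_\beta$ in $P_e$. We put $n_0=1$.
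\end{defn}

By the string equation,
\begin{equation}\label{eqn_2.1}
G^X_\beta=\int_{[\om_{0,2}(X,\beta)_x]^{vir}}\psi_1^{d-1}.
\end{equation}
No curve through $x$ is contracted by $\rho$, so composing with $\rho$ does not
destabilize the main component. Hence $G^X_\beta$ is the degree of the
push-forward of the virtual class to $P_e$.

\subsection{The dimension estimate}\label{sect_2.2}
Given $e$, choose a proper closed subset $\Sigma\subset Z$ such that $\rho$ is an
isomorphism over its complement, and every rational curve of degree at most $e$
not contained in $\Sigma$ lifts to a free curve. We have $x\notin\Sigma$. For a
stable map as above, let $d_0$ be the degree of $-K_X$ on the lift of the main
component. Let $r$ be the number of tails attached at points outside
$f^{-1}(\Sigma)$.

\begin{lemma}\label{lemma_2.1}
Each of these $r$ tails contains a curve with a free lift. The stable maps with
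given $(d_0,r)$ have an image in $P_e$ of dimension at most $d_0+r-1$.
\end{lemma}
\n{\bf Proof. }Such a tail has a nonconstant component that meets
$Z\setminus\Sigma$. The parametrized main component depends on $d_0$ parameters,
since it is constant or free. The positions of the $r$ tails add $r$ parameters.
The other tails are attached in the finite set $C_0\cap f^{-1}(\Sigma)$.
Finally we divide by $\CC^\ast$. q.e.d.

\begin{lemma}\label{lemma_2.2}
Let $Z=\bar X$ be a Fano variety with canonical singularities. The stable maps of
anticanonical degree $d$ have an image in $P_e$ of dimension at most $d-1$.
Outside a subset of smaller dimension, this image consists of the points of the
$V_\beta$ with $\beta$ crepant.
\end{lemma}
\n{\bf Proof. }The divisor $K_X-\rho^\ast K_{\bar X}$ is effective and
exceptional. So for a curve not contained in $\Sigma$, the degree of $-K_X$ on
its lift is at most its degree for $-K_{\bar X}$. Hence $d_0+2r\leq d$. As
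$-K_{\bar X}$ is ample, $d_0<d$ if there is any tail. Therefore $d_0+r=d$ only
for irreducible maps of crepant class. q.e.d.

\vs
In particular, for a Fano manifold $Y$ we get
\begin{equation}\label{eqn_2.2}
G^Y_\beta=n_\beta(Y),
\end{equation}
because the moduli space is unobstructed at the irreducible maps through $x$.

\section{Local models}\label{sect_3}

Let $\rho:X\to\bar X$ be as in Theorem \ref{theorem_1.1}. Let $\mc X\to B$ be
either a smoothing family or the trivial family $\bar X\times B$. Let $t$ be a
local coordinate on $B$ with $\bar X=\{t=0\}$. We write $\Delta$ for the germ of
a disc with coordinate $s$, mapped to $B$ by $t=s^\nu$. The integer $\nu$ may
always be replaced by a multiple.

\subsection{Sheets}\label{sect_3.1}
Let $E_i^\circ$ be the set of smooth points of $E_i$ that lie on no other
component of the exceptional locus.

\begin{defn}\label{defn_3.1}
A {\em sheet} at $y\in E_i^\circ$ is a holomorphic germ
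$$
\Phi:(X\times\Delta,(y,0))\to\mc X
$$
over $B$ whose restriction to $s=0$ is $\rho$. We identify two sheets if, after a
base change, they differ by a germ of an automorphism of $X\times\Delta$ over
$\Delta$ that is the identity on $s=0$. The number of sheets at $y$, which might
a priori be infinite, is denoted by $c(y)$.
\end{defn}

The next lemma is the place where discrepancy zero is used. Jacobians of
families of arcs play a similar role in the work on the Nash problem \cite{dFD}.

\begin{lemma}\label{lemma_3.1}
Let $h:S\to (X,y)$ be a submersion from a germ of a manifold. Let
$\Psi:S\times\Delta\to\mc X$ be a germ over $B$ with $\Psi|_{s=0}=\rho\circ h$.
Then there is a unique sheet $\Phi$ such that $\Psi=\Phi\circ\tilde h$ for some
extension $\tilde h:S\times\Delta\to X\times\Delta$ of $h$ over $\Delta$.
\end{lemma}
\n{\bf Proof. }Let $\Omega$ be a generator near $\rho(y)$ of an invertible sheaf
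$\mc O(mK_{\mc X/B})$, with $m>0$. Then $\theta=\Psi^\ast\Omega$ is a section of
$(\Omega^n_{S\times\Delta/\Delta})^{\otimes m}$, and we claim that it is
holomorphic outside a set of codimension two. For a smoothing, this is because
the preimage of the singular points of the fibres lies in
$h^{-1}(E_i)\times\{0\}$. For the trivial family, $\Psi$ lifts to $X$ outside a
set of codimension two, and $\rho^\ast\Omega$ is holomorphic. By Hartogs' theorem
$\theta$ is holomorphic.

On $s=0$ we have $\theta=h^\ast\rho^\ast\Omega$. Since $E_i$ has discrepancy zero,
this does not vanish. On a dense open set $\theta$ is pointwise the $m$-th power
of a decomposable $n$-form, so by continuity this holds everywhere. The kernels
of these forms make up a subbundle of corank $n$ of the relative tangent bundle.
On a dense open set it is the kernel of $d\Psi$. Hence it is integrable, and
$\Psi$ is constant on its leaves.

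The local space of leaves is smooth over $\Delta$, and $h$ identifies its special
fibre with $(X,y)$. So it is isomorphic to $X\times\Delta$, and $\Psi$ descends
to a sheet. In any other factorization the fibres of $\tilde h$ are the same
leaves. This gives the uniqueness. q.e.d.

\subsection{Branches of the space of maps}\label{sect_3.2}
Let $W$ be a component of the space of free maps $\PP^1\to X$, of crepant class
and anticanonical degree $d$. A general $f\in W$ avoids the divisors of positive
discrepancy, and any given subset of codimension two. So it meets the exceptional
locus only at points
$$
y_j=f(w_j)\in E^\circ_{i_j},\qquad 1\leq j\leq k,
$$
and does so transversally. We call the $w_j$ the {\em contact points}. As $f$
varies, each $y_j$ sweeps out a dense subset of its divisor.

By lifting to $X$, one sees that a dominant family of maps $\PP^1\to\bar X$ of
degree $d$ has dimension at most $d+n$. Hence $W$ maps birationally onto a dense
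subset of a component $\bar W$ of $\Mor(\PP^1,\bar X)$.

Let $\mc H$ be the closure of the part of $\Mor(\PP^1,\mc X/B)$ over $t\neq 0$,
with its reduced structure. Any component of $\mc H$ that contains $\bar W$ is a
dominant family, and so has dimension $d+n+1$. Let $m_W\geq 0$ be the
multiplicity of $\bar W$ in the divisor $\{t=0\}$ of $\mc H$.

\begin{prop}\label{prop_3.2}
For $f$ in a dense Zariski open subset of $W$,
$$
m_W=\prod_{j=1}^k c(y_j).
$$
\end{prop}
\n{\bf Proof. }Define a {\em branch} at $f$ to be a germ
$$
b:(W\times\Delta,(f,0))\to\Mor(\PP^1,\mc X/B)
$$
over $B$ that restricts to composition with $\rho$ on $s=0$. We identify branches
in the same way as sheets.

We first show that there are $m_W$ branches. For suitable $\nu$, the
normalization of $\mc H\times_B\Delta$ has a generically reduced special fibre.
As $f$ is general, it then has exactly $m_W$ points over $\rho f$. At each of
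them it is smooth over $\Delta$ with special fibre $(W,f)$. These germs give
$m_W$ distinct branches. Conversely, a branch is a finite map from a smooth germ
of dimension $d+n+1$, so it lifts to one of these germs. The lift is the identity
on $s=0$, hence an isomorphism.

The evaluation map of $\PP^1\times W$ is a submersion at $(w_j,f)$. So by Lemma
\ref{lemma_3.1} a branch determines a sheet at each $y_j$. It remains to show
that each collection of sheets $\Phi_1,\ldots,\Phi_k$ comes from exactly one
branch.

Choose small discs $D_j$ around the $w_j$. Let $D_0$ be the complement in $\PP^1$
of smaller closed discs. Consider the germ of $D_j\times X\times\Delta$ along the
graph of $f$, and the germ of $D_0\times(\mc X\times_B\Delta)$ along the graph of
$\rho f$. Over the annulus $D_0\cap D_j$ the map $\Phi_j$ is an isomorphism
between them, because $\rho$ is an isomorphism there. Gluing gives a germ $\mc U$
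of a complex manifold along a copy of $\PP^1$. It is submersive over
$\PP^1\times\Delta$ and has a map to $\mc X$. Its fibre over $s=0$ is the germ of
$\PP^1\times X$ along the graph of $f$.

We have $H^1(f^\ast T_X)=0$. By Kodaira's stability theorem \cite{Kod}, the
nearby sections in the fibres of $\mc U\to\Delta$ form a germ that is smooth over
$\Delta$, with special fibre $(W,f)$. Mapping them to $\mc X$ gives a branch with
sheets $\Phi_j$. Any branch with these sheets lifts, by the maps $\tilde h$ of
Lemma \ref{lemma_3.1}, to a family of sections of $\mc U$. It therefore factors
through the branch just constructed, by a map that is the identity on $s=0$.
q.e.d.

\vs
For the trivial family $m_W=1$. Hence we have
\begin{corollary}\label{cor_3.3}
In the trivial family, the only sheet at a point $y_j$ of a general $f\in W$ is
the one given by $\rho$.
\end{corollary}

\subsection{The number of sheets}\label{sect_3.3}

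\begin{prop}\label{prop_3.4}
There are integers $c_i\geq 0$ such that $m_W=\prod c_i^{E_i\cdot\beta}$ for
every component $W$ of every crepant class $\beta$.
\end{prop}
\n{\bf Proof. }If there is no sheet at any point of $E_i^\circ$, set $c_i=0$. By
Proposition \ref{prop_3.2}, the formula then holds for all $W$ that meet $E_i$.

Suppose that there is a sheet at some point of $E_i^\circ$. In an affine
embedding of $\mc X$ it has the form $\rho+s\eta$, where $\eta$ solves a system
of polynomial equations. By Artin approximation \cite{Ar} the system has a
solution on an \'etale neighborhood. So $c(y)\geq 1$ on a dense Zariski open
subset of $E_i$.

Next we show that two distinct sheets $\Phi,\Phi'$ at $y$ stay distinct at nearby
points. Take a small polydisc $U$ around $y$ with $E_i=\{z_1=0\}$. Near
$(U\setminus E_i)\times\{0\}$ the map $\Phi^{-1}\circ\Phi'$ is defined, and has
an expansion
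$$
z+\sum_{l\geq 1}a_l(z)s^l.
$$
If the sheets agree at one point of $U\cap E_i$, the $a_l$ extend across $E_i$
near that point. By Hartogs' theorem they extend to $U$. The series converges
near a torus $|z_1|=\cdots=|z_n|=\epsilon$, $s=0$. By the maximum principle it
converges near $(y,0)$, and the sheets agree at $y$.

Now let $W$ meet only divisors that carry sheets. For general $f$ all the factors
in Proposition \ref{prop_3.2} are nonzero, hence finite. They are lower
semicontinuous and their product is constant, so each is locally constant. Thus
$c$ is constant on a dense Zariski open subset of each $E_i$ that $W$ meets. Let
$c_i$ be this value. The divisors not yet considered occur only together with a
factor $0$, and for them any value will do. q.e.d.

\section{Proof of theorem \ref{theorem_1.1}}\label{sect_4}

\subsection{The smoothing}\label{sect_4.1}
Embed $\mc X$ in $\PP^M\times B$ by a multiple of $-K_{\mc X/B}$. After an
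\'etale base change and shrinking $B$, choose a section through a very general
point $x\in\bar X$, and coordinates in which this section is constant. It avoids
the sets $\Sigma$ of the nearby fibres, since the closure of their union meets
$\bar X$ in a proper subset.

Fix $\gamma\neq 0$, of anticanonical degree $d$. For general $t$, let $\zeta_t$
be the sum of the closures in $P_e$ of the spaces $V_{\beta'}(\mc X_t)$ with
$\beta'\mapsto\gamma$. By \eqref{eqn_2.2}, its degree is the left side of
\eqref{eqn_1.3}. The limit cycle $\zeta_0$ has dimension $d-1$ and the same
degree.

The space of stable maps to $\mc X/B$ is proper over $B$. So $\zeta_0$ is
supported on the image of the stable maps to $\bar X$ of class $\gamma$. By Lemma
\ref{lemma_2.2}, it is a combination of components of the $V_\beta$ with $\beta$
crepant and $\beta\mapsto\gamma$.

Such a component $V$ lies in some $W$. As $x$ is very general, a general point of
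$V$ is a general point of $W$. On each branch, the evaluation at $\infty$ is a
submersion to $\mc X\times_B\Delta$. So each branch meets the condition
$f(\infty)=x$ in a germ that is smooth over $\Delta$ with special fibre $V$. For
$s\neq 0$ these germs are embedded and disjoint, since maps through $x$ are
smooth points of $\Mor(\PP^1,\mc X_t)$. Hence $V$ has multiplicity $m_W$ in
$\zeta_0$. Proposition \ref{prop_3.4} now gives \eqref{eqn_1.3}.

\subsection{The resolution}\label{sect_4.2}
Let $\beta$ be crepant, with $d\geq 2$. The virtual class in \eqref{eqn_2.1} has
dimension $d-1$. By Lemma \ref{lemma_2.2}, its push-forward to $P_e$ is again a
combination of components of the $V_{\beta_0}$ with $\beta_0$ crepant. The stable
maps over a general point $f$ of such a component are obtained by attaching to
$f$, at its contact points, trees that $\rho$ contracts. We show that these trees
contribute independently of each other and of $f$.

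Consider the pointed curves $(f;w_1,\ldots,w_k)$, up to reparametrization, where
$f$ is free of crepant class and meets $E^\circ_{i_j}$ transversally at $w_j$.
The $w_j$ are distinct, and there may be other contact points. Call an
irreducible component $\mc W$ of this space a {\em marked component}. Near a
general point, $\mc W$ is identified with a local chart of
$\om_{0,0}(\bar X)_{red}$.

Let $\alpha=(\alpha_1,\ldots,\alpha_k)$ be nonzero contracted classes. Over this
chart, the stable maps to $X$ with a tree of class $\alpha_j$ at $w_j$, and no
other trees, form an open and closed part of the moduli space. It is proper over
the chart. If $\sum K_X\cdot\alpha_j=0$, its virtual class pushes forward to
$$
m(\mc W;\alpha)\,[\mc W]
$$
for a rational number $m(\mc W;\alpha)$. Otherwise we set $m(\mc W;\alpha)=0$.
For $k=0$ the number is $1$.

Given $\mc W_1$ and $\mc W_2$, let $\partial$ be a component of the space of
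curves $u=f_1\cup f_2$, with $f_i\in\mc W_i$, glued at one unmarked point. The
evaluation maps are submersions, so for general $u$ both $f_i$ are general and
the node maps to a general point. The curve $u$ is unobstructed. Its smoothings,
with the markings of both parts, lie in one marked component $\mc W_3$. We call
it a {\em join} of $\mc W_1$ and $\mc W_2$.

\begin{lemma}\label{lemma_4.1}
For general $u\in\partial$, each stable map to $\bar X$ near $\rho u$ has the
form $\rho u'$ with $u'$ near $u$.
\end{lemma}
\n{\bf Proof. }If not, another local component of $\om_{0,0}(\bar X)$ contains the
image of $\partial$. As $u$ is general, curve selection with parameters gives a
germ
$$
b:(\partial\times\Delta,(u,0))\to\om_{0,0}(\bar X)
$$
that is composition with $\rho$ on $s=0$, and whose general value does not have
the stated form. The bundle $u^\ast T_X$ is globally generated, so the evaluation
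map of the universal curve over $\partial$ is a submersion at each contact point.
By Lemma \ref{lemma_3.1} and Corollary \ref{cor_3.3}, the family of maps given by
$b$ lifts to $X$ near each contact point. It lifts elsewhere because $\rho$ is an
isomorphism there. Thus $b$ comes from a deformation of $u$, a contradiction.
q.e.d.

\begin{lemma}\label{lemma_4.2}
For a join we have
$$
m(\mc W_3;\alpha^1,\alpha^2)=m(\mc W_1;\alpha^1)\,m(\mc W_2;\alpha^2).
$$
\end{lemma}
\n{\bf Proof. }Both sides vanish unless $K_X$ has total degree zero on the
classes in $\alpha^1,\alpha^2$, so assume this. Let $O$ be the smooth deformation
space of $u$. By Lemma \ref{lemma_4.1} it maps homeomorphically onto a chart of
$\om_{0,0}(\bar X)$. So over all of $O$, the stable maps with the prescribed
trees form an open and closed part of the moduli space, proper over $O$. In
Borel-Moore homology its virtual class pushes forward to
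$m(\mc W_3;\alpha^1,\alpha^2)[O]$.

The smoothing parameter $\tau$ of the node is a coordinate on $O$, and
$\{\tau=0\}=\partial$. Intersect with this divisor. By the splitting axiom
\cite{Be}, the virtual class becomes the product of the virtual classes for
$(\mc W_1,\alpha^1)$ and $(\mc W_2,\alpha^2)$, each with one more point, pulled
back along the diagonal of $X$. If $K_X$ has degree zero on both groups, this
pushes forward to
$$
m(\mc W_1;\alpha^1)\,m(\mc W_2;\alpha^2)[\partial].
$$
If not, one of the two factors has larger dimension than its $\mc W_i$, and
pushes forward to zero. q.e.d.

\vs
For each $E_i$ that is met by a free curve of crepant class, fix a marked
component $\mc R_i$ with a single marking, on $E_i$.

\begin{prop}\label{prop_4.3}
$m(\mc W;\alpha_1,\ldots,\alpha_k)=\prod_{j=1}^k m(\mc R_{i_j};\alpha_j)$.
\end{prop}
\n{\bf Proof. }We move the last marking from $\mc W$ to $\mc R=\mc R_{i_k}$. Take
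general curves $(f;w_1,\ldots,w_k)\in\mc W$ and $(h;w)\in\mc R$ with
$h(w)=f(w_k)$. Join $w_k$ to $w$ by a constant component, and put the $k$-th
marking on that component.

Let $\mc S$ be the space of $k$-pointed stable maps whose $j$-th marking lies on
$E_{i_j}$. At our curve $\mc S$ is smooth, and the smoothing parameters of the
two nodes are part of a coordinate system. Indeed, the first $k-1$ conditions
only fix the positions of transverse intersections. The pull-back of $T_X$ is
globally generated, so $ev_k$ is a submersion even when both nodes are kept.
Hence the irreducible curves nearby lie in a single marked component $\mc W_3$.

If we smooth only the node at $w_k$, the last marking lands on $f$. So $\mc W_3$
is a join of $\mc W$ and an unmarked component. If we smooth only the node at
$w$, the marking lands on $h$. So $\mc W_3$ is also a join of $\mc W'$ and
$\mc R$, where $\mc W'$ is obtained from $\mc W$ by forgetting $w_k$. By Lemma
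\ref{lemma_4.2},
$$
m(\mc W;\alpha)=m(\mc W_3;\alpha)
=m(\mc W';\alpha_1,\ldots,\alpha_{k-1})\,m(\mc R;\alpha_k).
$$
The claim follows by induction. q.e.d.

\vs
Set
$$
\sigma_i=1+\sum_{\alpha\neq 0}m(\mc R_i;\alpha)q^\alpha,
$$
and $\sigma_i=1$ if there is no $\mc R_i$. The virtual class in \eqref{eqn_2.1}
is obtained from that of $\om_{0,0}(X,\beta)$ by flat pull-back and restriction
to a very general $x$. Neither step changes the multiplicities. A general curve
of class $\beta_0$ has $E_i\cdot\beta_0$ contact points on $E_i$. Summing over
all the ways of attaching trees, we find that $V_{\beta_0}$ contributes
$$
n_{\beta_0}\,q^{\beta_0}\prod_i\sigma_i^{E_i\cdot\beta_0}.
$$
This proves \eqref{eqn_1.2}, and with it Theorem \ref{theorem_1.1}.

\subsection{Proof of corollary \ref{cor_1.2}}\label{sect_4.3}
If $\rho$ is small then $\kappa=0$. So $G^X_\beta=n_\beta$, and (1) follows.

Since $-K_X$ is nef, the quantum differential equation shows that $L_X$ exists,
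with coefficients in the fraction field of the Novikov ring. By \eqref{eqn_1.2},
the coefficients of $G^X(t)$ lie in the monoid ring
$$
R=\QQ[\,\tilde q^\beta\;|\;n_\beta\neq 0\,].
$$
The coefficients of $L_X$ solve a linear system over $R$, so they can be chosen
in $R$. By \eqref{eqn_1.3}, the homomorphism $R\to\CC$ given by
$\tilde q^\beta\mapsto\prod c_i^{E_i\cdot\beta}$ takes $G^X(t)$ to $G^Y(t)$.
Extend it to a valuation ring of the fraction field of $R$. Divide $L_X$ by a
coefficient of least valuation and apply the homomorphism. The result is a
nonzero operator that annihilates $G^Y(t)$. Over $\CC(t)$ it therefore has $L_Y$
as a right factor. q.e.d.

\subsection{Examples}\label{sect_4.4}
Let $\bar X$ be the quadric cone surface, $X=\mathbb F_2$ and
$Y=\PP^1\times\PP^1$. Let $F$ be the fibre class. For $\beta=aF+b(E+2F)$ we have
$E\cdot\beta=a$ and $n_\beta=1/(a!\,b!^2\,(a+2b)!)$. Here $\sigma=1+q^E$ and
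$c=2$, and \eqref{eqn_1.3} is the identity
$$
\sum_{i+j=k}\frac{1}{i!^2\,j!^2}=\sum_{a+2b=k}\frac{2^a}{a!\,b!^2\,k!}.
$$

More generally, let $\bar X$ and $\rho$ be toric, with toric divisors $D_v$ on
$X$. Then $V_\beta$ is open in a space of monic polynomials of degrees
$D_v\cdot\beta$, and $n_\beta=1/\prod(D_v\cdot\beta)!$. So for any smoothing,
$d!$ times the coefficient of $t^d$ in $G^Y(t)$ is the constant term of
$$
\Big(\sum_v c_vz^v\Big)^d.
$$
The sum is over the lattice points on the boundary of the fan polytope of
$\bar X$, and $c_v=1$ at the vertices.

Finally, \eqref{eqn_1.2} and \eqref{eqn_1.3} hold for each $\gamma$ separately.
They are thus preserved when we multiply by $\prod_j(L_j\cdot\gamma)!$ for nef
line bundles $L_j$ on $\mc X$. This gives the same relation for the periods of
complete intersections, including the Calabi-Yau ones.

\section{Proof of theorem \ref{theorem_1.3}}\label{sect_5}

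In this section we apply \S\ref{sect_2} with $Z=X$.

\subsection{Necessity}\label{sect_5.1}
Suppose that $K_X+A$ is pseudo-effective. Then $A\cdot C\geq -K_X\cdot C$ for
every free curve $C$. Let $G^X_\beta\neq 0$ and $\beta\neq 0$. By
\eqref{eqn_2.1} and Lemma \ref{lemma_2.1}, some stable map of class $\beta$ has
$d_0+r\geq d$. Its main component is free or constant, and $r$ of its tails
contain free curves. Hence
$$
A\cdot\beta\geq d_0+2r\geq d=-K_X\cdot\beta.
$$
This is \eqref{eqn_1.4}.

\subsection{Bend and break}\label{sect_5.2}
For the converse we need the following statement. Its proof uses Mori's
reduction to positive characteristic \cite{Mo} and, as in \cite{MM} and
\cite{JLR}, breaks a curve at many points at once. We keep track of the number
of parameters of the rational curves that break off.

\begin{prop}\label{prop_5.1}
If $K_X+A$ is not pseudo-effective, it has negative degree on some free rational
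curve.
\end{prop}
\n{\bf Proof. }Choose a very ample $H$ and a rational $a>0$ such that $aH-A$ is
ample and $K_X+aH$ is not pseudo-effective. Embed $X$ by $H$. It suffices to
derive a contradiction from the assumption
\begin{equation}\label{eqn_5.1}
-K_X\cdot\Gamma\leq aH\cdot\Gamma\quad\mbox{for all free rational curves }\Gamma.
\end{equation}
By \cite{BDPP}, a class that is not pseudo-effective is negative on a covering
family of curves. So there is such a family with $-K_X\cdot C\geq a'H\cdot C$ for
some $a'>a$. Choose an integer $l$ so large that
$$
ae_0<l,\qquad\mbox{where}\quad e_0=(l+n+1)/a'.
$$
Let $\Sigma$ be as in \S\ref{sect_2.2}, for degrees up to $e_0$. Let $C\to X$ be
the normalization of a member of the family not contained in $\Sigma$, and let
$g$ be its genus.

Reduce modulo a large prime. Rational curves of degree at most $e_0$ that are not
contained in $\Sigma$ are still free and still satisfy \eqref{eqn_5.1}. Lemma
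\ref{lemma_2.1} holds with the same proof. So for $y\notin\Sigma$ and
$e'\leq e_0$, we have
\begin{equation}\label{eqn_5.2}
\dim\pi(\om_{0,2}(X,e')_y)\leq ae_0-1<l-1.
\end{equation}

Composing with a power of Frobenius, we get a map $f:C\to X$ for which
$L=f^\ast H$ has a degree $e$ as large as we wish. Set $b=\lceil e/e_0\rceil$.
Choose distinct points $p_1,\ldots,p_b\in C$ with $y_i=f(p_i)\notin\Sigma$. The
deformations of $f$ that fix the $y_i$ and the isomorphism class of $L$ have
dimension at least
$$
a'e-(n+1)g-nb.
$$
For large $e$ this is at least $lb$. Let $V$ be an irreducible family of such
maps, of dimension $lb$.

Fix $i$, and choose coordinates with $y_i=[1,0,\ldots,0]$. Choose a local
parameter $u$ and a trivialization of $L$ at $p_i$. The space $H^0(L)$ has a
basis $s_j=u^j+\cdots$, where $j$ runs over a subset of $\{0,\ldots,e\}$. A map
in $V$ is given by a unique tuple of sections
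$$
F=\sum_jF^{(j)}s_j,\qquad F^{(0)}=(1,0,\ldots,0).
$$
Sending it to $\sum F^{(j)}w^{e-j}$ gives an injection $V\to A_e$. Compactify
$A_e$ to a weighted projective space, with $P_e$ as its ample boundary divisor.

Let $\bar V$ be the closure of $V$ in the product of these $b$
compactifications. Let $h_i$ be the class of the $i$-th boundary divisor. Each
$h_i$ is nef and big on $\bar V$, so
$$
h_1^l\cdots h_b^l\cdot\bar V>0.
$$
Hence $\bar V$ has a point whose $i$-th coordinate $\xi_i$ lies, for every $i$,
on $P_e$ and on $l-1$ general hypersurfaces. Multiplication by $w^{e-e'}$ embeds
$P_{e'}$ in $P_e$. By \eqref{eqn_5.2}, we can choose the hypersurfaces so that
$\xi_i$ does not come from a stable map of degree $e'\leq e_0$.

Approach this point by a one-parameter family in $V$. After a base change there
are functions $\lambda_i\to 0$ such that the vectors $\lambda_i^jF^{(j)}$
converge to the coordinates $\xi_i^{(j)}$ of $\xi_i$. In the chart
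$u=\lambda_iz$, the tuple $F$ then converges to the polynomial tuple
$$
\sum_j\xi_i^{(j)}z^j.
$$
Let $e_i\geq 1$ be its degree. At least $e_i$ of the $e$ zeros of a general
linear combination of the entries of $F$ tend to $p_i$. So $\sum e_i\leq e$, and
$e_i\leq e/b\leq e_0$ for some $i$.

The limit tuple defines a map $\PP^1\to X$ that sends $z=0$ to $y_i$. At each of
its base points, stable reduction attaches a tree of rational curves whose degree
is the multiplicity of the base point. With $w=1/z$, this exhibits $\xi_i$ as the
image of a stable map of degree $e_i\leq e_0$. That contradicts the choice of the
hypersurfaces. q.e.d.

\subsection{Sufficiency}\label{sect_5.3}
Suppose that $K_X+A$ is not pseudo-effective, and let $\Gamma$ be the curve given
by Proposition \ref{prop_5.1}. Consider the classes of free curves whose
anticanonical degree is at least that of $\Gamma$. Keep those of least
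$A$-degree, and among them let $\beta$ have the largest anticanonical degree $d$.
Then $(K_X+A)\cdot\beta<0$.

Suppose that a stable map of class $\beta$ has a tail and satisfies
$d_0+r\geq d$. Add to the class of its main component the class of one free curve
from each of the $r$ tails. We get the class $\beta_1$ of a free curve, with
$$
A\cdot\beta_1\leq A\cdot\beta,\qquad -K_X\cdot\beta_1\geq d_0+2r\geq d+r.
$$
If $r=0$, the first inequality is strict. If $r>0$, the anticanonical degree
exceeds $d$. Both cases contradict the choice of $\beta$.

By Lemma \ref{lemma_2.1}, only irreducible maps contribute to \eqref{eqn_2.1}.
They are unobstructed, so
$$
G^X_\beta=n_\beta>0.
$$
Thus \eqref{eqn_1.4} fails, and Theorem \ref{theorem_1.3} is proved.

\subsection{Proof of corollary \ref{cor_1.4}}\label{sect_5.4}
Genus zero descendant invariants are determined by the primary ones \cite{KM},
and these agree with the symplectic invariants \cite{Si}. So $\phi$ preserves
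$K_X$ and the numbers $G_\beta$. By Theorem \ref{theorem_1.3},
$$
a(X,A)=\sup\Big\{\frac{-K_X\cdot\beta}{A\cdot\beta}\;\Big|\;\beta\neq 0,\
G^X_\beta\neq 0\Big\},
$$
which gives (1). If $X$ is Fano, a small positive multiple of any class $D$ has
the form $K_X+A$ with $A$ ample. Hence $D$ is pseudo-effective if and only if
$D\cdot\beta\geq 0$ whenever $G^X_\beta\neq 0$. This gives (2). q.e.d.

\end{document}
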